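\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Anabelian Problem for Solvable Covers of Affine Curves}
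\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fundamental group, Solvable cover, Wild ramification, Anabelian geometry}

\begin{abstract}
A smooth affine curve over an algebraically closed field of characteristic $p$ is shown to be determined as a scheme by the maximal $7$-step solvable pro-$\{p,\ell\}$ quotient of its fundamental group, where $\ell$ is any prime other than $p$. Neither prime can be omitted, and the metabelian quotient is not enough.
\end{abstract}

\maketitle

\section{Introduction}
Let $U$ be a smooth connected affine curve over an algebraically closed field $k$ of characteristic $p>0$, and let $\Sigma$ be a set of primes. Write $\Pi(U)$ for the maximal pro-$\Sigma$ quotient of $\pi_1(U)$, and $\Pi_m(U)$ for the maximal $m$-step solvable quotient of $\Pi(U)$. If $p\notin\Sigma$, then $\Pi(U)$ is free and remembers only the Euler characteristic of $U$ (\cite[XIII]{SGA1}). If $\Sigma=\{p\}$, it is free and remembers only the cardinality of $k$. Even the set of all finite quotients of $\pi_1(U)$ depends only on $p$ and the Euler characteristic (\cite{Ray2}, \cite{Har1}). Harbater (\cite{Har2}) asked whether the profinite group $\pi_1(U)$ nevertheless determines $U$ and $k$.

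Over arithmetic ground fields, where the Galois action is part of the data, one asks further how small a quotient of the fundamental group determines the curve. This is the subject of the $m$-step solvable and the pro-$\Sigma$ forms of Grothendieck's conjecture. The first was studied by Nakamura, Mochizuki and Yamaguchi (\cite{Nak}, \cite{Moc2}, \cite{Yam1}, \cite{Yam2}). Over finite fields the second is known for the set of all primes and for suitable infinite sets (\cite{Tam0}, \cite{ST}). We impose both restrictions at once, with no Galois action.

\begin{question}\label{q}
Are there an integer $m$ and a finite set $\Sigma$, depending only on $p$, such that the profinite group $\Pi_m(U)$ determines the scheme $U$?
\end{question}

The published results over algebraically closed fields concern the full or the tame fundamental group. Tamagawa (\cite{Tam1}, \cite{Tam2}) recovered the genus, the number of cusps and the inertia subgroups, and he recovered $U$ itself when the genus is zero and $k=\overline{\F}_p$. Sarashina (\cite{Sar}) treated once punctured elliptic curves over $\overline{\F}_p$. In arbitrary genus, only finitely many hyperbolic curves over $\overline{\F}_p$ share a fundamental group (\cite{Ray3}, \cite{PS}, \cite{Tam3}).

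In this paper we answer Question \ref{q} in every genus and over every algebraically closed field of positive characteristic.

\begin{theorem}\label{thm_intro}
(Theorem \ref{thm_main}) Assume that $\Sigma$ contains $p$ and at least one other prime. Let $U$ and $U'$ be smooth connected affine curves over algebraically closed fields $k$ and $k'$ of characteristic $p$. If $\Pi_7(U)\cong\Pi_7(U')$, then $U\cong U'$ as schemes, and in particular $k\cong k'$.
\end{theorem}

More precisely, for $n\ge 1$ an outer isomorphism $\Pi_n(U)\to\Pi_n(U')$ which lifts to $\Pi_{n+6}$ comes from a unique isomorphism of schemes. The untruncated statement and a version over arbitrary perfect fields follow (Corollaries \ref{cor_limit} and \ref{cor_perfect}). By the first paragraph, the condition on $\Sigma$ is necessary. The number $7$ cannot be replaced by $2$ (Proposition \ref{prop_two}), but we do not determine its least possible value.

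We outline the proof. The prime $\ell$ allows us to measure Swan conductors. The conductors of Heisenberg covers determine a bilinear form on Artin--Schreier classes, and the complete local ring at a cusp is recovered as the ring of scalars of this form. So Artin--Schreier covers can be moved in algebraic families on both sides, up to a finite ambiguity coming from unramified covers. We remove the ambiguity in conductor one by degenerating the covers and locating the jumps of their Hasse--Witt invariants. This recovers the values of logarithmic differentials at the cusps. The variation of these values in a further family of covers then shows that the isomorphism of local fields is algebraic.

Detecting ramification by $\ell$-adic Betti numbers, and moduli by Hasse--Witt invariants, are ideas of Tamagawa (\cite{Tam1}, \cite{Tam2}) and Raynaud (\cite{Ray1}, \cite{Ray3}). Local fields with finite residue field were recovered from their filtered Galois groups by Mochizuki and Abrashkin (\cite{Moc1}, \cite{Abr}), and the use of ramification in nilpotent extensions for this purpose is due to Abrashkin. The bilinear form is the one in \cite[\S4]{Ray1}, and recovering a ring from a bilinear map is a known device (see \cite{Mya}). The proof of Proposition \ref{prop_values} is in the spirit of \cite{Zil}.

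Section \ref{sec_prelim} collects the facts on ramification and tame covers that we need. The local fields are recovered in Section \ref{sec_local}. Section \ref{sec_degen} contains the degeneration, which is applied to logarithmic differentials in Section \ref{sec_log}. The main theorem is proved in Section \ref{sec_main}.

\section{Preliminaries}\label{sec_prelim}
From now on $\Sigma$ contains $p$ and a fixed prime $\ell\neq p$. The letters $U$ and $V$ denote smooth connected affine curves. The \emph{cusps} of such a curve are the points added in its smooth compactification. For a cusp $x$ we write $\cO_x\subset K_x$ for the complete local ring and its fraction field. Put $\wp(f)=f^p-f$, and let $F$ and $C$ denote the Frobenius and Cartier operators.

\subsection{Group theory}
A \emph{cover} of $U$ is the connected \'etale cover attached to an open subgroup of $\Pi(U)$. It has \emph{level} $\le i$ if this subgroup contains the $i$-th closed derived subgroup. An \emph{$m$-isomorphism} from $U$ to $U'$ is an isomorphism of profinite groups $\phi\colon\Pi_m(U)\to\Pi_m(U')$.

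Let $V$ be a cover of level $\le i\le m$. The $(m-i)$-th derived subgroup of $\Pi(V)$ contains the $m$-th derived subgroup of $\Pi(U)$. So $\phi$ determines a cover $V'$ of $U'$ and an $(m-i)$-isomorphism from $V$ to $V'$. We write $\phi$ also for all induced maps on characters, and we mark the objects attached to $U'$ with a prime.

\subsection{Ramification}
Let $K=k((t))$. For $f\in K$ let $\|f\|$ be the negative of its valuation, and put $\|f\,dt/t\|=\|f\|$. The Swan conductor $\sw[f]\ge0$ of a class in $H^1(K,\F_p)=K/\wp(K)$ is the least pole order of a representative.

\begin{lemma}\label{lem_sw}
Let $\nu\ge0$ and $\|f\|\le p\nu$. Then $\sw[f]\le\nu$ if and only if $\|df\|\le\nu$.
\end{lemma}

\begin{proof}
Write $f=f_0+a^p$, where no exponent in $f_0$ is divisible by $p$. Then $[f]=[f_0+a]$, $\|a\|\le\nu$ and $\|f_0\|=\|df\|$. If $\|f_0\|>\nu$, then $f_0+a$ has a pole of order prime to $p$, and this order is the conductor.
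\end{proof}

Let $L/K$ be separable of degree $e$. There is an integer $\delta\ge0$ such that
\begin{equation}\label{eq_herbrand}
\|\omega\|_L=e\|\omega\|-\delta,\qquad \sw_L[f]=e\sw[f]-\delta
\end{equation}
for every differential $\omega$ of $K$, and every $f\in K$ whose conductor exceeds the upper jumps of the Galois closure of $L$. If $L$ is generated by Artin--Schreier roots of elements $g$ with $\|g\|\le m$, then these jumps are at most $m$ and $\delta\le em$ (\cite[Chapters IV and VI]{Ser2}).

Let $X$ be the compactification of $U$ and put $A_x=K_x/\wp(K_x)$. Since $H^2(X,\F_p)=0$, there is an exact sequence
\begin{equation}\label{eq_loc}
0\to H^1(X,\F_p)\to H^1(U,\F_p)\to\textstyle\bigoplus_x A_x\to0 .
\end{equation}

\begin{lemma}\label{lem_cusps}
A $2$-isomorphism $\phi$ maps $H^1(X,\F_p)$ onto $H^1(X',\F_p)$. There is a unique bijection $x\mapsto x'$ of cusps for which $\phi$ induces isomorphisms $A_x\to A_{x'}$, and these preserve conductors. The curves $X$ and $X'$ have the same genus.
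\end{lemma}

\begin{proof}
The Euler characteristic $\mathrm{eu}(V)=1-\dim H^1(V,\F_\ell)$ is preserved for covers of level $\le1$. If $V$ is defined by a nonzero $\chi\in H^1(U,\F_p)$, then $\mathrm{eu}(V)=p\cdot\mathrm{eu}(U)-(p-1)S(\chi)$, where $S(\chi)$ is the sum of the local conductors. So $\phi$ preserves $S$ and its zero set $H^1(X,\F_p)$.

By the ultrametric inequality, $a,b\in\bigoplus A_x$ have disjoint supports exactly when $S(a+b)=S(a)+S(b)$. A nonzero element lies in a single summand exactly when it is not a sum of two nonzero elements with disjoint supports. Hence $\phi$ matches the summands. The Euler characteristic and the number of cusps give the genus.
\end{proof}

These bijections commute with deck transformations. They also commute with the projection $V\to U$ when $\phi$ induces a $2$-isomorphism on $V$, because $v$ lies over $x$ exactly when the restriction map $A_x\to A_v$ is nonzero.

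\subsection{Hasse--Witt invariants}
Let $Y$ be the compactification of $V$. An \emph{$\ell$-character} is a character $\psi\colon\pi_1(V)\to k^\times$ of $\ell$-power order. Let $\widetilde Y\to Y$ be the corresponding cyclic cover, and let $L_\psi$ be the $\psi$-eigensheaf in the direct image of $\cO_{\widetilde Y}$. The \emph{exponent} $a_c(\psi)\in[0,1)$ at a cusp $c$ is the valuation of a local generator of $L_\psi$, normalized on $Y$. Then $\deg L_\psi=-\sum a_c(\psi)$. Modulo $\Z$ the exponents are additive in $\psi$, and every family in $\Z[1/\ell]/\Z$ with sum zero occurs. The \emph{Hasse--Witt invariant} $\gamma(\psi)$ is the multiplicity of $\psi$ in $H^1(\widetilde Y,\F_p)\otimes k$, the part of $H^1(\widetilde Y,\cO)$ on which $F$ is bijective.

Fix a power $q>1$ of $p$ with $q\equiv1\pmod\ell$. Suppose that the exponents of $\psi$ lie in $\frac1\ell\Z$. Then $\psi^q$ has the same exponents and $L_{\psi^q}=L_\psi^q(D)$, where $D=(q-1)\sum a_c(\psi)\,c$. Raising to the $q$-th power gives a semilinear map
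\[
\Phi_\psi\colon H^1(Y,L_\psi)\to H^1(Y,L_{\psi^q})
\]
between spaces of equal dimension. We have $\gamma(\psi)=h^1(L_\psi)$ if and only if $\Phi_{\psi^{q^j}}$ is bijective for all $j\ge0$.

\begin{lemma}\label{lem_exp}
Let $\phi$ be a $3$-isomorphism from $V$ to $V'$, and fix an identification $k=k'$. Then $\phi$ preserves Hasse--Witt invariants. If $V$ has at least two cusps, there is a unique $u\in\Z_\ell^\times$ with $a_{c'}(\phi\psi)\equiv u\,a_c(\psi)$ modulo $\Z$ for all $c$ and $\psi$.
\end{lemma}

\begin{proof}
Lemma \ref{lem_cusps} applies to the cover defined by $\psi$. This gives the first statement, and shows that the number of points above $c$ is preserved. So the surjections $a_c$ and $a_{c'}\circ\phi$ onto $\Q_\ell/\Z_\ell$ have the same kernel, and they differ by a unit $u_c$. The exponents sum to zero on both sides, so all the $u_c$ are equal.
\end{proof}

We use the following result on theta divisors (\cite[Th\'eor\`eme 4.1.1]{Ray1}, \cite[Theorem 2.5]{Tam2}).

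\begin{theorem}[Raynaud, Tamagawa]\label{thm_theta}
Let $Y$ be a smooth connected projective curve, $Q$ a power of $p$, and $D$ an effective divisor of degree $d(Q-1)$ with $d\in\{0,1\}$. For all $L$ in a dense open subset of $\mathrm{Pic}^{-d}(Y)$, the $Q$-th power map $H^1(Y,L)\to H^1(Y,L^Q(D))$ is bijective.
\end{theorem}

\begin{lemma}\label{lem_count}
Let $J^\circ$ be a dense open subset of an abelian variety $J$ of dimension $g\ge1$. There is a point $G$ of $\ell$-power order such that $p^jG\in J^\circ$ for all $j\ge0$.
\end{lemma}

\begin{proof}
For $n$ a power of $\ell$, a fixed divisor contains $O(n^{2g-2})$ points of $J[n]$ (\cite[\S4.3]{Ray1}, \cite[\S3]{Tam2}). The powers of $p$ induce at most $n$ permutations of $J[n]$. So only $O(n^{2g-1})$ of the $n^{2g}$ points are excluded.
\end{proof}

\begin{notation}\label{not_a}
Put $r=\ell+3$, $a_2=\cdots=a_{r-1}=1/\ell$ and $a_r=1-1/\ell$. Thus $\sum a_i=2$. A tuple $(\lambda_2,\dots,\lambda_r)$ of distinct points of $\PP^1$ is \emph{special} if $\Phi_\psi=0$, where $\psi$ is the character with exponent $a_i$ at $\lambda_i$ and no other ramification. This condition is invariant under $\mathrm{PGL}_2$. Since $L_\psi=\cO(-2)$, a finite tuple is special exactly when the coefficient $\mathcal H(\lambda_2,\dots,\lambda_r)$ of $z^{q-1}$ in $\prod(z-\lambda_i)^{a_i(q-1)}$ vanishes. If $\lambda_r=\infty$, the last factor is omitted.
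\end{notation}

\begin{lemma}\label{lem_special}
There are $\F_p$-linearly independent $w_1,\dots,w_r\in k$ such that $(w_2,w_3,\dots,w_r)$ is special and $(w_1+w_2,w_3,\dots,w_r)$ is not.
\end{lemma}

\begin{proof}
First take $\lambda_r=\infty$. The coefficient in question is then a symmetric form of degree $n=(q-1)/\ell$ in $\ell+1\ge3$ variables. Its value at $(1,0,\dots,0)$ is $\pm1$, so no difference $\lambda_i-\lambda_j$ divides it. Hence the special tuples form a nonempty hypersurface in the space of distinct tuples.

Let $S$ be a component of this hypersurface. It is stable under $\mathrm{PGL}_2$. For distinct $\lambda_i\in k$ and general $a$, the elements $1/(a-\lambda_i)$ are $\F_p$-independent. So a general point of $S$ has finite, independent coordinates. Since $S$ is stable under translation, its equation involves some $\lambda_i$ with $i<r$, and by symmetry we may choose $S$ so that it involves $\lambda_2$. Then $\mathcal H(\,\cdot\,,w_3,\dots,w_r)$ is a nonzero polynomial for general $(w_2,\dots,w_r)\in S$. Now take $w_1$ general.
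\end{proof}

\subsection{Admissible covers}\label{sub_adm}
Let $R$ be a power series ring over $k$, one of whose variables is $\eps$. Let $\mathcal Y$ be a stable pointed curve over $R$ whose nodes have local equations $ut=\eps$. Consider a system of $\ell$-characters $\psi_B$ of the components $B$ of the closed fibre, punctured at the nodes and the marked points. Call it \emph{balanced} if the two exponents at each node add up to an integer.

We recall two facts on tame admissible covers (\cite{Wew}, \cite{ACV}). A balanced system is the reduction of a cyclic admissible cover of $\mathcal Y$ over $R_1=R[\eps^{1/N}]$, for some power $N$ of $\ell$. So it extends to an $\ell$-character $\psi$ on each geometric fibre with $\eps\ne0$, punctured at the marked points. Conversely, every $\ell$-character of such a fibre arises in this way.

\begin{lemma}\label{lem_adm}
Assume that all exponents of the balanced system lie in $\frac1\ell\Z$. Then there is $h\in R_1$ with the following properties. At a point with $\eps\neq0$, it vanishes exactly when $\Phi_\psi$ is not bijective. At a point with $\eps=0$, it vanishes exactly when $\Phi_{\psi_B}$ is not bijective for some component $B$ of that fibre.
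\end{lemma}

\begin{proof}
The module $H^1(\cO)$ of the admissible cover is free over $R_1$ and commutes with base change. Let $h$ be the determinant of the $q$-th power map from its $\psi$-part to its $\psi^q$-part. On a singular fibre, $H^1(\cO)$ is an extension of the cohomology of the normalization by the cohomology of the dual graph. Frobenius is bijective on the latter.
\end{proof}

\section{The Local Field at a Cusp}\label{sec_local}
Let $\phi$ be a $3$-isomorphism from $U$ to $U'$. Fix a cusp $x$ and put $K=K_x=k((t))$ and $K'=K_{x'}$. For a differential $\omega$ of $K$, the infimum of $\|\omega+dh\|$ over $h\in K$ equals $p\|C\omega\|$.

\begin{lemma}\label{lem_heis}
Let $m,n,\nu$ be positive integers with $n\ge3m$ and $n+m/p\le\nu\le n+m$. Let $f_j,g_j\in K$ and $f'_j,g'_j\in K'$ be finitely many elements with $\phi[f_j]=[f'_j]$ and $\phi[g_j]=[g_j']$. Assume that $\|f_j\|,\|f'_j\|\le n$ and $\|g_j\|,\|g'_j\|\le m$. Then
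\[
p\,\big\|C\big(\textstyle\sum g_j\,df_j\big)\big\|\le\nu\iff p\,\big\|C\big(\textstyle\sum g'_j\,df'_j\big)\big\|\le\nu .
\]
\end{lemma}

\begin{proof}
Choose roots $\wp(x_j)=f_j$ and $\wp(y_j)=g_j$, and let $\alpha_j,\beta_j$ be the associated characters of the absolute Galois group $G_K$. Let $L$ be generated over $K$ by the $y_j$. Put $b=\sum f_jy_j^p\in L$ and choose $z$ with $\wp(z)=b$. Then $u(\sigma)=\sigma z-z-\sum\beta_j(\sigma)x_j$ lies in $\F_p$ and satisfies
\begin{equation}\label{eq_cochain}
u(\sigma\tau)=u(\sigma)+u(\tau)+\textstyle\sum\alpha_j(\sigma)\beta_j(\tau).
\end{equation}
Two solutions of \eqref{eq_cochain} differ by a character of $G_K$. So the restrictions of the solutions to $G_L$ are the classes $[b+h]$ with $h\in K$.

Extend $\alpha_j,\beta_j$ to $\pi_1(U)$ using \eqref{eq_loc}. The same construction gives a solution of \eqref{eq_cochain} on $\pi_1(U)$. It factors through a $p$-group of class at most two, so $\phi$ carries it to a solution for $\phi\alpha_j,\phi\beta_j$. Apply Lemma \ref{lem_cusps} to the cover cut out by the $\beta_j$. It follows that $\mu=\min_{h\in K}\sw_L[b+h]$ is the same on both sides. So are the integers $e,\delta$ of \eqref{eq_herbrand}. Put $\omega=\sum g_j\,df_j$. It remains to show that $\mu\le e\nu-\delta$ if and only if $p\|C\omega\|\le\nu$.

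We have $db=\omega+\sum y_j\,df_j$ and $\|y_j\,df_j\|_L\le e(n+m/p)-\delta\le e\nu-\delta$. Let $\|h\|\le n+m$. Then $\|b+h\|_L\le e(n+m)\le p(e\nu-\delta)$, because $\delta\le em$ and $n\ge3m$. By Lemma \ref{lem_sw},
\[
\sw_L[b+h]\le e\nu-\delta\iff\|\omega+dh\|\le\nu .
\]
In particular $\sw_L[b]\le e(n+m)-\delta$. By \eqref{eq_herbrand}, the left side cannot hold for a class $[h]$ of conductor greater than $n+m$. The right side cannot hold if $\|dh\|>n+m$. So the restriction on $h$ is harmless on both sides, and the claim follows.
\end{proof}

Call a sequence $(f_i)$ in $K$ \emph{deep} if $\sw[f_i]\to\infty$ and $\|f_i\|-\sw[f_i]$ is bounded.

\begin{proposition}\label{prop_local}
There is a unique isomorphism of valued fields $\iota_x\colon K\to K'$ with the following property. Let $(f_i),(g_i),(f_i'),(g_i')$ be deep sequences with $\phi[f_i]=[f_i']$ and $\phi[g_i]=[g_i']$. If $dg_i/df_i\to a^p$ for some $a\in\cO_x^\times$, then $dg_i'/df_i'\to\iota_x(a)^p$.
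\end{proposition}

\begin{proof}
Uniqueness follows by taking $f_i=t^{-pi-1}$ and $g_i=a^pf_i$.

Fix $s\ge1$ and put $R=\cO_x/t^s$. For a multiple $n\ge2p(s+1)$ of $p$, let $M_n$ be the group of classes of conductor $\le n$ modulo those of conductor $\le n-ps$. By Lemma \ref{lem_sw}, the map $[f]\mapsto df$ identifies $M_n$ with the exact forms of size $\le n$ modulo those of size $\le n-ps$. Any representative with $\|f\|\le p(n-ps)$ may be used here. Let $a\in R$ act by multiplication by $a^p$. Then $M_n$ is free over $R$ with basis $t^{-n+i}$, $1\le i\le p-1$.

Let $m$ and $n\ge3m$ be two such integers. Let $Q$ be the free $R$-module of rank one consisting of forms of size $\le(n+m)/p-1$ modulo those of size $\le(n+m)/p-1-s$. The formula $\langle f,g\rangle=C(g\,df)$ defines an $R$-bilinear map $M_n\times M_m\to Q$. It is perfect, since $\langle t^{-n+i},t^{-m+j}\rangle$ generates $Q$ if $i+j=p$ and is zero otherwise. Apply Lemma \ref{lem_heis} with $\nu=n+m-p(s+1)$. It shows that $\sum\langle f_j,g_j\rangle=0$ if and only if $\sum\langle\phi f_j,\phi g_j\rangle=0$. So there is an additive bijection $Q\to Q'$ compatible with $\phi$ and the pairings.

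Transport multiplication by $a\in R$ to additive endomorphisms $a_n,a_m,a_Q$ of $M'_n,M'_m,Q'$. Then $a_Q\langle f,g\rangle=\langle a_nf,g\rangle=\langle f,a_mg\rangle$. For $c\in R'$ we get
\[
a_Q(c\langle f,g\rangle)=\langle a_nf,cg\rangle=c\,a_Q\langle f,g\rangle .
\]
Hence $a_Q$ is multiplication by an element $\iota(a)\in R'$, and by perfectness so are $a_n$ and $a_m$. By symmetry $\iota\colon R\to R'$ is a ring isomorphism. It is the only one for which $\phi$ is semilinear on $M_m$, and likewise on $M_n$. Two values of $m$ can be paired with a common $n$, so $\iota$ is independent of $m$. These isomorphisms are compatible as $s$ grows, and their limit gives $\iota_x$.

Finally, consider sequences as in the statement and fix $s$. Let $m$ be the least multiple of $p$ above $\sw[f_i]$. For large $i$ we have $[g_i]=a\cdot[f_i]$ in $M_m$. Therefore $\|dg_i'-\iota_x(a)^pdf_i'\|\le m-ps$, while $\|df_i'\|>m-p$. This gives the required limit.
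\end{proof}

Note that $\iota_x$ maps $k=\bigcap_j K^{p^j}$ onto $k'$.

\begin{corollary}\label{cor_local}
\hfill
\begin{enumerate}
\item Let $V$ be a cover of $U$ on which $\phi$ induces a $3$-isomorphism, and let $v$ be a cusp over $x$. Then $\iota_v$ extends $\iota_x$, and the maps $\iota_v$ commute with deck transformations.
\item If $\phi$ is a $4$-isomorphism, then $\phi[f]=[\iota_xf]$ for all $f\in K_x$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq_herbrand}, a deep sequence in $K_x$ is deep in $K_v$. So (1) follows from uniqueness. For (2), extend $[f]\ne0$ to a character of $\pi_1(U)$ and apply (1) to the cover it defines. Then $\iota_v$ is equivariant, and it takes a root of $\wp(z)=f$ to a root of $\wp(z)=\iota_xf$.
\end{proof}

\section{Degeneration of Covers of Conductor One}\label{sec_degen}
This section concerns a single curve.

\begin{notation}\label{not_E}
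Let $V$ have compactification $X$ of genus at least $2$, and let $y\neq y_1$ be cusps. Let $t$ be a uniformizer at $y$. Put $T=t^{-1}\cO_y/\cO_y$ and $H=H^1(X,\F_p)$. Let $E$ be the group of classes in $H^1(X\setminus y,\F_p)$ of conductor at most $1$ at $y$.
\end{notation}

Let $f\in\cO(X\setminus y)$ represent $\chi\in E$. There is $g\in K_y$, unique modulo $\cO_y$, with $f-\wp(g)\in t^{-1}\cO_y$. Let $s(\chi)\in T$ be the class of $f-\wp(g)$, and let $e(\chi)$ be the class of $g$ in $H^1(X,\cO)=K_y/(\cO(X\setminus y)+\cO_y)$. This identifies $E$ with
\[
\{(e,s)\in H^1(X,\cO)\times T : Fe-e+s=0\text{ in }H^1(X,\cO)\}.
\]
So $E$ is an algebraic group, and $s\colon E\to T$ is an \'etale isogeny with kernel $H$. Lifting $e$ to $g$ by a fixed linear section, we may choose $f$ to depend algebraically on $\chi$, with $f-\wp(g)\in kt^{-1}+t\cO_y$.

Let $r$ and $a_i$ be as in Notation \ref{not_a}. Consider $\chi=(\chi_1,\dots,\chi_r)\in E^r$ such that the $s(\chi_i)$ are $\F_p$-independent. It defines an $\F_p^r$-Galois cover $Y_\chi\to X$, totally ramified at $y$. In terms of the standard basis of $\F_p^r$, put $\tau_2=\mathbf e_1+\mathbf e_2$ and $\tau_i=\mathbf e_i$ for $3\le i\le r$.

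\begin{definition}\label{def_Z}
Let $N$ be a power of $\ell$ and let $\rho$ be an unramified $\ell$-character of $X$. The set $Z(N,\rho)$ consists of those $\chi$ as above for which there are a point $b\in Y_\chi$ over $y_1$ and an $\ell$-character $\theta$ of $Y_\chi\setminus\{\tau_2b,\dots,\tau_rb\}$ such that
\[
\theta^N=1,\qquad a_{\tau_ib}(\theta)=a_i\ \ (2\le i\le r),\qquad \gamma(\theta\rho)<g(Y_\chi)+1 .
\]
\end{definition}

Here $g(Y_\chi)+1=h^1(L_{\theta\rho})$. The condition makes sense at all geometric points of $E^r$, and it defines a constructible subset. Indeed, over any irreducible subvariety, the finitely many curves involved form smooth families after a dominant quasi-finite base change, and $\gamma$ is then the rank of an iterate of Frobenius. The same holds for any other prescribed exponents.

\begin{proposition}\label{prop_degen}
Let $0\ne\eta\in H$ and put $\boldsymbol\eta=(\eta,0,\dots,0)\in E^r$. There are $N$, $\rho$ and an irreducible closed subset $Z_1\subset E^r$ with the following properties.
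\begin{enumerate}
\item The generic point of $Z_1$ lies in $Z(N,\rho)$.
\item The generic point of $Z_1-\boldsymbol\eta$ does not lie in $Z(N,\rho)$.
\item The image $s(Z_1)$ contains $0$ and lies in no proper closed subgroup of $T^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: two families.} Let $R$ be the complete local ring of $\A^r\times\A^1$ at $(w^0,0)$, where $w^0$ is a point given by Lemma \ref{lem_special}. Write $w_1,\dots,w_r,\eps$ for the coordinates. Let $W$ be the $\F_p$-span of the $w_j$, and let $W_i$ be the span of those with $j\ne i$. Put $P_W(z)=\prod_{w\in W}(z-w)$, and similarly for subspaces. Set $c_i=P_{W_i}(w_i)^{-p}\in R^\times$. The polynomials $z_i=P_{W_i}(z)/P_{W_i}(w_i)$ satisfy $\wp(z_i)=c_iP_W(z)$. So the torsor $\wp(z_i)=c_iu$ $(1\le i\le r)$ over the $u$-line is the torsor $P_W(z)=u$, with $\mathbf e_i$ acting by $z\mapsto z+w_i$. As it is connected, the $c_i$ are $\F_p$-independent at every point of $\Spec R$.

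Since $E\to T$ is \'etale, the point $(\eps c_i/t)_i$ of $T^r(R)$ lifts to a point $\chi_R\in E^r(R)$ which reduces to $0$. Consider the torsors over $(X\setminus y)_R$ given by $\chi_R$ and by $\chi_R+\boldsymbol\eta$. Over $R((t))$ both are isomorphic to $P_W(z)=\eps/t$. Blow up $X_R$ along $t=\eps=0$ and normalize in either torsor. In the chart $ut=\eps$ the result is \'etale over the base, and near $u=\infty$ it is smooth over $R$. We obtain curves $\mathcal Y_0$ and $\mathcal Y_\eta$ as in \S\ref{sub_adm}, marked at the points above $y_1$.

Their fibres over $\eps=0$ are as follows. The fibre of $\mathcal Y_0$ is the line $\PP^1_z$ with a copy of $X$ attached at each point of $W$. The fibre of $\mathcal Y_\eta$ is $\PP^1_z$ with a copy of $X_\eta$ attached along each coset of $\F_pw_1$ in $W$. Here $X_\eta\to X$ is the connected \'etale cover defined by $\eta$, and the attaching points are those above $y$.

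\emph{Step 2: the choice of $N$ and $\rho$.} Fix a section $b$ of $\mathcal Y_\eta$ over $y_1$. After translating $z$ by an element of $W$, we may assume that its component is attached along $\F_pw_1$. The points $\tau_ib$ then lie on distinct copies $B_i$ of $X_\eta$, and $B_i$ contains the node $z=w_i$. On $B_i$ choose an $\ell$-character with exponent $a_i$ at $\tau_ib$, exponent $1-a_i$ at that node, and no other ramification. On each remaining copy of $X_\eta$ choose a nontrivial unramified $\ell$-character.

Points of $\ell$-power order are dense in a Jacobian. So by Theorem \ref{thm_theta} we can choose these characters $\theta_B$ so that every $\Phi_{\theta_B}$ is bijective. On $\PP^1_z$ take the character with exponent $a_i$ at $w_i$. The resulting system is balanced. Extend it to a character $\theta$ as in \S\ref{sub_adm}, and let $N$ be a power of $\ell$ with $\theta^N=1$.

Consider the line bundles $G\in\mathrm{Pic}^0(X)$ for which the map
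\[
H^1(L_\vartheta\otimes G)\to H^1(L_{\vartheta^q}\otimes G^q)
\]
is bijective for the following finitely many characters $\vartheta$:
\begin{enumerate}
\item[(a)] the characters of $X\setminus\{y,y_1\}$ with $\vartheta^N=1$ and exponents in $\frac1\ell\Z$;
\item[(b)] the characters $\theta_B$ on the copies of $X_\eta$, with $G$ pulled back.
\end{enumerate}
Each condition holds on a dense open set. For (a) this is Theorem \ref{thm_theta}, and for (b) it holds near the origin. By Lemma \ref{lem_count}, we can choose $\rho$ so that all the bundles $L_\rho^{q^j}$ satisfy these conditions. Put $Z=Z(N,\rho)$.

\emph{Step 3: the family $\mathcal Y_0$.} We claim that $\chi_R$ maps no point of $\Spec R[1/\eps]$ into $Z$. On a geometric fibre, take any point over $y_1$ and any character $\vartheta$ satisfying the first two conditions of Definition \ref{def_Z}. Its reduction is a balanced system. Each copy of $X$ has one node and at most one ramified marked point, so the character on it is of type (a). The exponents at the nodes are therefore forced. On $\PP^1_z$ they are $a_2,\dots,a_r$, placed at a translate of $(w^0_1+w^0_2,w^0_3,\dots,w^0_r)$. This tuple is not special, and $\rho$ is trivial on $\PP^1_z$. By Lemma \ref{lem_adm}, $\Phi_{\vartheta\rho}$ is bijective. The same argument applies to each $(\vartheta\rho)^{q^j}$, which proves the claim.

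\emph{Step 4: the family $\mathcal Y_\eta$.} Let $h\in R_1$ be the function attached to $\theta\rho$ by Lemma \ref{lem_adm}. Along $\eps=0$ the copies of $X_\eta$ and their characters are constant. So by (b), the zero set of $h$ on $\eps=0$ is the hypersurface $\mathcal H(w_2,\dots,w_r)=0$, which contains the closed point. Hence $h$ is a nonzero nonunit. Let $\mathfrak p$ be a prime of height one containing it. Then $\eps\notin\mathfrak p$. Let $Z_1$ be the closure of the image of $\mathfrak p$ under $\chi_R+\boldsymbol\eta$. Then (1) holds, (2) follows from Step 3, and $Z_1$ contains $\boldsymbol\eta$.

The set $V(\mathfrak p,\eps)$ is a union of components of the above hypersurface, whose equation does not involve $w_1$. So it contains the formal line on which $\eps=0$ and only $w_1$ varies. Suppose that a nonzero additive polynomial vanishes on $s(Z_1)$. Substitute $\eps c_i$ for its variables, divide by the lowest power of $\eps$, and restrict to this line. After extracting a $p$-power root, we get a nontrivial $k$-linear relation among $c_1,\dots,c_r$ as functions of $w_1$. But a direct computation gives, for $i\ge2$,
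\[
c_i/c_1=-\big(P_{W_1\cap W_i}(w_1)/P_{W_1\cap W_i}(w_i)\big)^p .
\]
This is a polynomial in $w_1$. It vanishes at $0$ and at $w_j^0$ for $j\ne1,i$, and it equals $-1$ at $w_i^0$. So $1,c_2/c_1,\dots,c_r/c_1$ are linearly independent. This contradiction proves (3).
\end{proof}

\section{Logarithmic Differentials}\label{sec_log}
For a smooth projective curve $X$, let $\Lambda(X)$ be the group of regular differentials fixed by $C$. Then $\Lambda(X)\otimes k$ is the subspace of $H^0(X,\Omega)$ on which $C$ is bijective. Serre duality identifies $\Lambda(X)$ with the $\F_p$-dual of $H^1(X,\F_p)$ (\cite{Ser1}). So a $2$-isomorphism induces an isomorphism $\Lambda(X)\to\Lambda(X')$, which we write as $\omega\mapsto\omega'$. Given a uniformizer $t$ at $y$ and a differential $\omega$ regular at $y$, put $\omega(y)=\Res_y(\omega/t)$. At $y'$ we always use the uniformizer $t'=\iota_y(t)$.

\begin{proposition}\label{prop_values}
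In Notation \ref{not_E}, let $\phi$ be a $4$-isomorphism from $V$ to $V'$, and identify $k$ with $k'$ by $\iota_y$. Then $\omega(y)=\omega'(y')$ for all $\omega\in\Lambda(X)$.
\end{proposition}

\begin{proof}
Identify $T$ with $T'$ by $\iota_y$. By Corollary \ref{cor_local}, $\phi\colon E\to E'$ is an isomorphism of abstract groups over $T$. Let $P=E\times_TE'$, with identity component $P^0$. Define an abstract homomorphism
\[
\kappa\colon P\to H,\qquad\kappa(\chi,\chi')=\chi-\phi^{-1}\chi' .
\]
We first show that $\kappa(P^0)=0$. Otherwise take $0\neq\eta\in\kappa(P^0)$, and let $Z=Z(N,\rho)$ and $Z_1$ be as in Proposition \ref{prop_degen}.

Apply Lemma \ref{lem_exp} to the covers $Y_\chi$, which have level $\le1$. The unit $u$ for $Y_\chi$ equals the unit for $V$, since pullback preserves exponents above $y_1$. So $Z'=\phi(Z)$ is given by Definition \ref{def_Z} for $V'$, with $\phi\rho$ and the exponents $ua_i$. In particular $Z'$ is constructible.

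Let $\widetilde Z$ be an irreducible component of the preimage of $Z_1$ in $P^r$. It maps onto $Z_1$. By constructibility, there is a dense open subset $\widetilde Z_0\subset\widetilde Z$ on which the sets
\[
\Delta=\{d\in H^r:\chi+d\in Z\},\qquad\Delta'=\{d\in H^r:\chi'+\phi d\in Z'\}
\]
do not depend on the point $(\chi,\chi')$. Since $Z'=\phi(Z)$, we have $\Delta'=\Delta+\kappa(\chi,\chi')$ at each such point. Therefore $\kappa$ maps differences of points of $\widetilde Z_0$ into the stabilizer of $\Delta$ under translation.

These differences generate a closed connected subgroup of $P^r$. By Proposition \ref{prop_degen}(3) it maps onto $T^r$, so it equals $(P^0)^r$. Hence $\boldsymbol\eta$ stabilizes $\Delta$. But $0\in\Delta$ and $-\boldsymbol\eta\notin\Delta$, by parts (1) and (2). This contradiction shows that $\kappa(P^0)=0$.

For $\chi\in E$ put $\langle\chi,\omega\rangle=\Res_y(e(\chi)\omega)$. This is an algebraic homomorphism extending the duality on $H$. The equation $C\omega=\omega$ and the residue theorem give $\wp\langle\chi,\omega\rangle=-\Res_y(s(\chi)\omega)$. The kernel of the \'etale isogeny $P^0\to T$ consists of pairs $(\eta,\phi\eta)$ with $\eta\in H$. So the function $\langle\chi,\omega\rangle-\langle\chi',\omega'\rangle$ on $P^0$ descends to a polynomial $a(s)$ in the coordinate $s$ of $T$. It satisfies $a(s)^p-a(s)=(\omega'(y')-\omega(y))s$. Comparing degrees gives $\omega(y)=\omega'(y')$.
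\end{proof}

\begin{proposition}\label{prop_beta}
Let $V$ have compactification $X$ of genus at least $2$, and let $\phi$ be a $5$-isomorphism from $V$ to $V'$. Let $x\neq y$ be cusps such that $\iota_x$ and $\iota_y$ give the same identification $k=k'$. For $\omega\in\Lambda(X)\otimes k$ and $j\ge1$, there are differentials $\beta_j(\omega)$ on $X$ and $\beta'_j(\omega)$ on $X'$ such that
\begin{enumerate}
\item they are regular away from $y$ and $y'$ respectively;
\item $\beta_j(\omega)-t^{-p^j}\omega$ and $\beta_j'(\omega)-t'^{-p^j}\omega'$ have at most simple poles at $y$ and $y'$;
\item $\iota_x$ takes the expansion of $\beta_j(\omega)$ at $x$ to that of $\beta'_j(\omega)$ at $x'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By linearity we may assume that $\omega\in\Lambda(X)$. For $f\in\cO(X\setminus x)$ consider the equation
\begin{equation}\label{eq_alpha}
C\alpha-\alpha=C(f\omega),\qquad\alpha\in H^0(X\setminus x,\Omega).
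\end{equation}
For large $J$ the form $C^{J+1}(f\omega)$ has at most one simple pole, so it is regular. The solutions of \eqref{eq_alpha} are then
\begin{equation}\label{eq_sol}
\alpha=\alpha_0-\sum_{j=1}^JC^j(f\omega),\qquad\alpha_0\in H^0(X,\Omega),\quad C\alpha_0-\alpha_0=C^{J+1}(f\omega).
\end{equation}
They exist and form a coset of $\Lambda(X)$. Let $h(f)\subset k$ be the set of all values $\zeta\omega(y)+\alpha(y)$, where $\wp(\zeta)=f(y)$ and $\alpha$ solves \eqref{eq_alpha}. This is a coset of the finite group $h(0)$, and it is additive in $f$. Define $h'$ in the same way using $\omega'$.

Suppose that $[f]\ne0$ in $A_x$. Let $\pi\colon Y\to X$ be the cover $\wp(z)=f$, with $\sigma z=z+1$. We have $C(z\omega)=z\omega-C(f\omega)$. A form on $Y$ which is fixed by $C$ and regular away from the single point over $x$ is regular. So the forms $z\omega+\alpha$ are exactly the $\xi\in\Lambda(Y)$ with $\sigma\xi-\xi=\pi^*\omega$, and $h(f)$ is the set of their values above $y$.

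The trace $\Lambda(Y)\to\Lambda(X)$ is dual to restriction, hence surjective, and its composite with $\pi^*$ is $\sum\sigma^i$. So the maps $\omega\mapsto\omega'$ commute with $\pi^*$ as well as with $\sigma$. Proposition \ref{prop_values} applies to $Y$, since the corresponding cover of $V$ has level $\le1$. We conclude that $h(f)=h'(f')$ whenever $f'\in\cO(X'\setminus x')$ represents the image under $\phi$ of the global class of $f$.

Now let $f\in\cO(X\setminus x)$ and $f'\in\cO(X'\setminus x')$ be nonconstant, with $\iota_xf-f'\in\cO_{x'}$ and $f(y)=f'(y')=0$. For all but finitely many $s\in k$, the class of $sf$ is ramified at $x$. By Corollary \ref{cor_local}, its image under $\phi$ differs from the class of $sf'$ by an element of the finite group $H^1(X',\F_p)$. Therefore all the sets $h(sf)-h'(sf')$ lie in one finite set.

Put $s=u^{p^{J+1}}$, with $J$ large for both $f$ and $f'$. By \eqref{eq_sol}, the function
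\begin{equation}\label{eq_growth}
\alpha_0(y)-\alpha_0'(y')-\sum_{j=1}^J\big(C^j(f\omega)(y)-C^j(f'\omega')(y')\big)\,u^{p^{J+1-j}}
\end{equation}
takes finitely many values on the set of triples $(u,\alpha_0,\alpha_0')$ satisfying
\[
\alpha_0=C\alpha_0-uC^{J+1}(f\omega),\qquad\alpha'_0=C\alpha'_0-uC^{J+1}(f'\omega').
\]
Write these equations in coordinates and raise them to the $p$-th power. They express the $p$-th power of each coordinate as a linear combination of the coordinates and $u^p$. So they define a curve finite over the $u$-line. At a pole of $u$ on a component of this curve, no coordinate has a larger pole than $u$. Since \eqref{eq_growth} is constant on the component, every coefficient in the sum vanishes. We have $(C^j\xi)(y)^{p^j}=\Res_y(t^{-p^j}\xi)$ for $\xi$ regular at $y$, and $J$ is arbitrarily large. Hence
\begin{equation}\label{eq_res}
\Res_y(ft^{-p^j}\omega)=\Res_{y'}(f't'^{-p^j}\omega')\qquad\text{for all }j\ge1.
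\end{equation}

By Riemann--Roch there are differentials $\beta,\beta'$ satisfying (1) and (2). By \eqref{eq_res} and the residue theorem, $\Res_x(f\beta)=\Res_{x'}(f'\beta')$. Identify $K_x$ with $K_{x'}$ by $\iota_x$, and let $\mathcal V$ be the finite dimensional space of expansions $H^0(X,\Omega)+H^0(X',\Omega)$. An element of $K_x$ which is orthogonal to $\mathcal V$ under the residue pairing is either regular or has the polar part of a pair $f,f'$ as above. So it is orthogonal to $\beta-\beta'$. Thus $\beta-\beta'\in\mathcal V$, and changing $\beta$ and $\beta'$ by regular differentials gives (3).
\end{proof}

\begin{corollary}\label{cor_alg}
In Proposition \ref{prop_beta}, assume that $\omega_0,\omega_1\in\Lambda(X)\otimes k$ have orders $0$ and $1$ at $y$. Then $\iota_x$ restricts to an isomorphism $k(X)\to k(X')$. It takes the place $y$ to $y'$ and the function $\omega_1/\omega_0$ to $\omega_1'/\omega_0'$.
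\end{corollary}

\begin{proof}
Let $M$ be the subfield of $k(X)$ which $\iota_x$ maps into $k(X')$. It contains $k$ and all ratios of the forms $\beta_j(\omega_i)$. The functions $\beta_j(\omega_0)/\beta_2(\omega_0)$ have poles of unbounded order at $y$, and of bounded order at any other point. So $y$ is the only place of $k(X)$ above its restriction to $M$. The function $\beta_2(\omega_1)/\beta_2(\omega_0)\in M$ is a uniformizer at $y$. Hence $M=k(X)$.

The resulting morphism $X'\to X$ is \'etale at $x'$, so it is separable. The two curves have the same genus, which is at least $2$, so the morphism is an isomorphism. It matches the poles of $\beta_2(\omega_0)$ and $\beta'_2(\omega_0)$, which are $y$ and $y'$. Finally, $\beta_j(\omega_1)/\beta_j(\omega_0)$ tends to $\omega_1/\omega_0$ in $K_y$ as $j\to\infty$, and likewise in $K_{y'}$.
\end{proof}

\section{Reconstruction of the Curve}\label{sec_main}

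\begin{theorem}\label{thm_main}
Let $n\ge1$ and let $\phi\colon\Pi_{n+6}(U)\to\Pi_{n+6}(U')$ be an isomorphism. There is a unique isomorphism of schemes $U\to U'$ which induces the same isomorphism $\Pi_n(U)\to\Pi_n(U')$ as $\phi$, up to an inner automorphism.
\end{theorem}

\begin{proof}
Fix a cusp $x_0$ of $U$ and identify $k$ with $k'$ by $\iota_{x_0}$. Let $V_1$ be a Galois cover of level $\le n$ whose compactification $X_1$ has genus at least $3$. Such covers are cofinal among those of level $\le n$, because Artin--Schreier covers have unbounded genus. Let $c$ be a cusp of $V_1$ over $x_0$.

By Theorem \ref{thm_theta} and Lemma \ref{lem_count}, there is a line bundle $L$ of $\ell$-power order on $X_1$ such that $H^0(L(2c))=0$ and all the maps $F\colon H^1(L^{p^j})\to H^1(L^{p^{j+1}})$ are bijective. Let $X\to X_1$ be the maximal abelian \'etale cover of exponent $\ell^a$, where $a$ is large enough to trivialize $L$. Let $V\subset X$ be the preimage of $V_1$. It is a Galois cover of $U$ of level $\le n+1$, so $\phi$ induces a $5$-isomorphism on it.

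By Serre duality, $H^0(X_1,\Omega\otimes L^{-1})$ lies in $\Lambda(X)\otimes k$ and contains sections of orders $0$ and $1$ at $c$. Let $S$ be the set of cusps of $V$ over $x_0$. It is a Galois orbit with at least three elements. So forms $\omega_0,\omega_1$ as in Corollary \ref{cor_alg} exist at every $y\in S$. By Corollary \ref{cor_local}, all the $\iota_x$ with $x\in S$ agree on $k$. Hence each of them restricts to an isomorphism $k(V)\to k(V')$.

This isomorphism is independent of $x$. Indeed, given two points of $S$, let $y$ be a third. By Corollary \ref{cor_alg}, the two isomorphisms take $y$ to $y'$, and they agree on $k$ and on a uniformizer at $y$. So they are equal. By Corollary \ref{cor_local}(1), the common isomorphism is equivariant for $\phi\colon\Gal(V/U)\to\Gal(V'/U')$, and it is compatible with enlarging $V_1$ and $a$.

In the limit we obtain a $\phi$-equivariant isomorphism between the composita of the function fields of all covers of level $\le n$. Taking invariants gives $k(U)\cong k(U')$. The cusps are exactly the places which ramify in these composita. So we have an isomorphism $U\cong U'$ which induces $\phi$ on $\Pi_n$.

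For uniqueness, let an automorphism of the scheme $U$ act trivially on $\Pi_1(U)$. By \eqref{eq_loc}, it fixes each cusp $x$ and acts trivially on $A_x$. The automorphism it induces on $K_x$ then has the property of Proposition \ref{prop_local} for $\phi=\mathrm{id}$. So it is the identity.
\end{proof}

Theorem \ref{thm_intro} follows from the case $n=1$.

\begin{corollary}\label{cor_limit}
The isomorphisms of schemes $U\to U'$ correspond bijectively to the isomorphisms $\Pi(U)\to\Pi(U')$ modulo inner automorphisms.
\end{corollary}

\begin{proof}
An isomorphism $\Pi(U)\to\Pi(U')$ induces a $5$-isomorphism on every cover. So the preceding proof applies with no restriction on the level of $V_1$.
\end{proof}

Let $U_0$ be a smooth geometrically connected affine curve over a perfect field $k_0$ of characteristic $p$, and let $U$ be its base change to the algebraic closure $k$. Let $\widetilde\Pi_7(U_0)$ be the quotient of $\pi_1(U_0)$ by the kernel of $\pi_1(U)\to\Pi_7(U)$.

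\begin{corollary}\label{cor_perfect}
If an isomorphism $\widetilde\Pi_7(U_0)\to\widetilde\Pi_7(U_0')$ maps $\Pi_7(U)$ onto $\Pi_7(U')$, then $U_0\cong U_0'$ as schemes.
\end{corollary}

\begin{proof}
We get an isomorphism $\Gal(k/k_0)\cong\Gal(k'/k'_0)$ compatible with the actions on $\Pi_1(U)\cong\Pi_1(U')$. By uniqueness, the isomorphism $U\to U'$ of Theorem \ref{thm_main} is equivariant. So it descends.
\end{proof}

\begin{proposition}\label{prop_two}
For fixed $p$ and $\Sigma$, the group $\Pi_2(\A^1_k)$ depends only on the cardinality of $k$. In particular Theorem \ref{thm_intro} fails for $\Pi_2$.
\end{proposition}

\begin{proof}
The group $\Pi_1=\Pi_1(\A^1_k)$ is pro-$p$. By Artin--Schreier--Witt theory, its character group is $\bigoplus_{p\nmid i}W(k)\otimes\Q_p/\Z_p$, where $i$ runs over positive integers and $W(k)$ is the ring of Witt vectors. The conductor of a nonzero character is the maximum of $ip^{d_i-1}$ over its nonzero components, where $p^{d_i}$ is the order of the $i$-th component (see \cite{KW}). So $\Pi_1$, together with the conductors of its characters, depends only on $|k|$.

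By the Schur--Zassenhaus theorem, $\Pi_2(\A^1_k)=M\rtimes\Gamma$. Here $\Gamma$ is the free metabelian pro-$p$ group with abelianization $\Pi_1$, and it acts through $\Pi_1$. The module $M$ is the product over $l\in\Sigma\setminus\{p\}$ of the limits of the lattices $H_1(V,\Z_l)$, taken over the abelian covers $V$. As $l\ne p$, it is determined by the multiplicities of the characters of $\Pi_1$. By the Grothendieck--Ogg--Shafarevich formula, a nontrivial character $\chi$ has multiplicity $\sw(\chi)-1$, and the trivial one does not occur. This proves the first statement. For the second, compare the algebraic closures of $\F_p$ and $\F_p(u)$.
\end{proof}

\begin{remark}
So the least $m$ that can replace $7$ in Theorem \ref{thm_intro} satisfies $3\le m\le7$. The proof depends on wild covers at a cusp. It says nothing about tame fundamental groups or projective curves.
\end{remark}

\end{document}
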